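\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{nThm}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Negative Einstein metrics on simply connected $5$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

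\begin{document}

\maketitle

{\small
\noindent{\bf Abstract}

\smallskip\noindent
We perform surgery on short closed geodesics in compact quotients of
$\Hy^3\times\Hy^2$ and show that the result again carries an Einstein metric.
It follows that every closed simply connected spin$^c$ $5$-manifold with
$b_2\geq2$ admits Einstein metrics with $\Ric=-2g$, and that their volume can
be arbitrarily large. In particular, Einstein metrics of both signs coexist in
dimension $5$. We also obtain closed simply connected negative Einstein
manifolds in every odd dimension $n\geq5$.

\medskip
\noindent{\bf R\'esum\'e}

\smallskip\noindent
Par chirurgie le long de g\'eod\'esiques courtes dans des quotients compacts de
$\Hy^3\times\Hy^2$, nous construisons des m\'etriques d'Einstein de constante
$-2$ et de volume arbitrairement grand sur toute vari\'et\'e spin$^c$ ferm\'ee
simplement connexe de dimension $5$ telle que $b_2\geq2$.
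}

\section{Introduction}

Smale \cite{Smale} and Barden \cite{Barden} proved that a closed simply
connected $5$-manifold is determined by its second homology group and its
second Stiefel--Whitney class. Their list is the natural place to test one of
the basic questions of \cite{Besse}: does every closed manifold of dimension at
least $5$ carry an Einstein metric? No obstruction is known. Most of the
examples on the list come from Sasakian geometry \cite{BG}, which provides
positive Einstein metrics on all the connected sums $\#k(S^2\times S^3)$ (see
\cite{BG}, \cite{Kollar2}). These methods reach only spin manifolds, and
Koll\'ar \cite{Kollar1} showed that they allow very few torsion groups. For
instance, they exclude $H_2=\Z^k\oplus(\Z/7)^4$.

Less is known when the Einstein constant is negative. The closed examples come
from locally symmetric spaces, K\"ahler--Einstein metrics, the Dehn fillings of
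Anderson and Bamler \cite{Anderson}, \cite{Bamler}, the branched covers of
Fine--Premoselli and Hamenst\"adt--J\"ackel \cite{FP}, \cite{HJ}, and products
of these. Only the K\"ahler ones can be simply connected, and to our knowledge
the existence of a simply connected example was open in every odd dimension.
Likewise, the manifolds we know to carry Einstein metrics of both signs, found
by Catanese--LeBrun \cite{CL}, Kotschick \cite{Kotschick} and recently
LeBrun--Li \cite{LL}, have even dimension at least $8$.

On a hyperbolic manifold, a Bochner formula of Koiso \cite{Koiso} makes the
linearized Einstein operator positive. Montcouquiol \cite{Mont} carried this
argument over to cone-manifolds. He works with $L^2$ tensors in the Bianchi
gauge, separates variables around the singular locus, and observes that a bound
on the cone angles removes the harmful Fourier modes. His conclusion is an
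infinitesimal rigidity theorem.

Our purpose is to use the same scheme to prove existence. Koiso's constant does
not depend on the injectivity radius, so it survives when a closed geodesic
becomes very short. We replace a neighborhood of such a geodesic by a small
Ricci-flat space in which the geodesic bounds a disc. Separation of variables
leaves one harmful mode. It is removed by a rotation symmetry, that is, by cone
angles smaller than $2\pi$ in the quotient.

\subsection{Presentation of the results}

Our main result is the following.

\begin{nThm}[\ref{main}]
Let $Z$ be a closed simply connected spin$^c$ $5$-manifold with $b_2(Z)\geq2$.
Then $Z$ carries a sequence of metrics $g_j$ with $\Ric(g_j)=-2g_j$ and
$\vol(Z,g_j)\to\infty$.
\end{nThm}

The theorem applies to all simply connected spin $5$-manifolds with
$b_2\geq2$, whatever their torsion. Both hypotheses come from the construction.
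We start from an oriented surface bundle over an oriented $3$-manifold, which
is always spin$^c$. The fiber contributes one to $b_2$, and the surgery
contributes another. We prove nothing about the remaining manifolds, among them
$S^5$.

Three consequences are drawn in section \ref{secMain}. The manifolds
$\#k(S^2\times S^3)$, $k\geq2$, carry Einstein metrics of both signs. The
Einstein constants of unit volume metrics on a fixed closed manifold can be
unbounded, which is impossible in dimension $4$ by the Gauss--Bonnet formula.
Finally, closed simply connected negative Einstein manifolds exist in every
dimension $n\geq4$.

Section \ref{secSurg} describes the surgery, defines the \emph{admissible
sequences} of manifolds to which it is applied, and gives an approximate
solution. Section \ref{secEin} sets up the equation, and section \ref{secRap}
states the topological results that we quote. Section \ref{secIPP} contains two
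inequalities obtained by integration by parts. The analysis is done in section
\ref{secLin}, and leads to a surgery theorem.

\begin{nThm}[\ref{surgery}]
Let $(Y_j)$ be an admissible sequence, and let $Z_j$ be obtained from $Y_j$ by
surgery on its short geodesics. For $j$ large, $Z_j$ carries a metric with
$\Ric=-2g$ and volume $(1+o(1))\vol(Y_j)$.
\end{nThm}

In section \ref{secTop} we build admissible sequences for which $Z_j$ is a
prescribed manifold. The base of the bundle is a large Dehn surgery on a
periodic hyperbolic knot, so a single short geodesic normally generates its
fundamental group. The monodromy along this geodesic is a periodic map of the
fiber, chosen so that the surgery kills the group of the fiber too. The torsion
of $Z_j$ is then prescribed through the Alexander module of the knot.

\section{Short geodesics and their surgeries}\label{secSurg}

Throughout, $n$ is $5$ or $7$ and $d=n-3$. We give $\Hy^3$ curvature $-1$ and
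$\Hy^2$ curvature $-2$, so that $\Hy^3\times(\Hy^2)^{d/2}$ has $\Ric=-2g$. Let
$(Y,g)$ be a closed manifold locally isometric to this space.

Let $c$ be a simple closed geodesic of length $4\pi\e/d$, whose normal holonomy
is $e^B$ with $B$ skew-symmetric and small. Turning a parallel normal frame at
constant speed by $e^{-B}$ makes it close up. We call the result the
\emph{short framing} of $c$. It gives rescaled Fermi coordinates
$$(\tau,x)\in S^1\times\R^{n-1},\qquad S^1=\R/\tfrac{4\pi}{d}\Z,$$
in which the distance to $c$ is $\e r$, with $r=|x|$. If $\e\to0$ and $B\to0$,
then $\e^{-2}g$ converges smoothly on compact sets to $d\tau^2+|dx|^2$. An
isometry preserving $c$ and its orientation commutes with the holonomy, hence
with $B$. It therefore has the form
\begin{equation}\label{action}
(\tau,x)\mapsto(\tau+\tau_0,Ux),\qquad U\in O(n-1).
\end{equation}

\begin{Def}\label{adm}
Consider a sequence of such manifolds $Y_j$, each with a fixed number $m$ of
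oriented simple closed geodesics $c^1,\dots,c^m$, and a finite group $G_j$ of
isometries preserving each of them. The sequence is \emph{admissible} if:
\begin{itemize}
\item[(a)] the lengths $4\pi\e_i/d$ of the $c^i$ tend to $0$ with bounded
ratios, and their holonomies tend to the identity;
\item[(b)] the $1$-neighborhoods of the $c^i$ are disjoint embedded tubes, and
every unit ball of $Y_j$ has volume at least $\e_1^{n-2}$;
\item[(c)] for each $c^i$, the matrices $U$ of the elements of $G_j$ have no
common nonzero fixed vector;
\item[(d)] $Y_j$ is finitely covered by a Riemannian product
$M^3\times\Sigma^{d/2}$ of closed oriented manifolds. The lifts of
$G_j$-invariant tensors are invariant under an orientation preserving isometry
$\psi$ of $\Sigma$, acting on any one factor, and $\psi$ fixes no nonzero
holomorphic quadratic differential.
\end{itemize}
\end{Def}

The data $M,\Sigma,\psi$ may depend on $j$. We usually omit the index $j$. We
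write $\e$ for $\e_i$ near $c^i$, and for $\e_1$ in global formulas. Constants
$C$ do not depend on $j$.

Let $Z$ be the result of surgery on the $c^i$ with their short framings. On
each new piece $\R^2\times S^{n-2}$ we use the Riemannian
Schwarzschild--Tangherlini metric
$$g_S=f\,d\tau^2+f^{-1}dr^2+r^2g_{S^{n-2}},\qquad f=1-r^{-d},\quad r\geq1.$$
It is complete and Ricci-flat, and it is smooth at $r=1$ because $\tau$ has
period $4\pi/d$. It differs from the flat metric by $O(r^{-d})$, with the
corresponding decay of derivatives.

Choose $R=R_j\to\infty$ so slowly that $\e R^n\to0$ and that, on
$\{r\leq3R\}$, the metric $\e^{-2}g$ is within $R^{-2n}$ of the flat one in
$C^4$. Define $\hat g$ on $Z$ to be $\e^2g_S$ for $r\leq R$ and $g$ outside
$\{r\leq2R\}$, and interpolate with a fixed cutoff function of $r/R$. By
\eqref{action}, $G$ acts isometrically on $(Z,\hat g)$.

Let $\rho=\e r$ where $\e r\leq1$, and $\rho=1$ elsewhere. The curvature of
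$\hat g$ is $O(\rho^{-2})$ and its covariant derivative is $O(\rho^{-3})$. For
a fixed small $\eta>0$ we also have
\begin{equation}\label{volume}
\vol B(z,\eta\rho(z))\geq C^{-1}\e^{n-2}\rho(z)^2\qquad\text{for all }z\in Z.
\end{equation}
Indeed, in the tubes such a ball contains an embedded slab of width comparable
to $\rho$ and thickness comparable to $\e$, and
$\e\rho^{n-1}\geq\e^{n-2}\rho^2$. Elsewhere \eqref{volume} follows from (b) and
volume comparison.

\section{The Einstein equation in the Bianchi gauge}\label{secEin}

We follow the conventions of \cite{Besse}. On symmetric $2$-tensors, set
$$\beta h=\delta h+\tfrac12d\tr h,\qquad Lh=\n^*\n h-2\mathring Rh,\qquad
Q(h)=\int|\n h|^2-2\langle\mathring Rh,h\rangle.$$
The notation $\|\cdot\|$ stands for the $L^2$ norm. We shall solve
$\Phi(h)=0$, where
$$\Phi(h)=\Ric(\hat g+h)+2(\hat g+h)+\delta^*_{\hat g+h}\beta_{\hat g}h.$$
Let $E=\Ric(\hat g)+2\hat g$. The variation formula for the Ricci tensor
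(\cite{Besse}, \S1.K) gives
\begin{equation}\label{expansion}
\Phi(h)=E+\tfrac12Lh+\tfrac12(E\circ h+h\circ E)+\mathcal N(h).
\end{equation}
Here $\mathcal N(h)$ is a sum of terms of type $h*\n^2h$, $\n h*\n h$ and
$O(\rho^{-2})*h*h$, with coefficients depending smoothly on $h$.

The gauge term is harmless, by the classical fact that compact expanding Ricci
solitons are Einstein.

\begin{Lem}\label{soliton}
If $\Ric(g)+2g+\delta^*_g\omega=0$ on a closed connected $n$-manifold, then
$\Ric(g)=-2g$.
\end{Lem}

\begin{proof}
The metric evolves under Ricci flow by scaling and diffeomorphisms. Hence
$$-\n^*\n\scal+X\cdot\scal+2|\Ric|^2+4\scal=0$$
for some vector field $X$. At a minimum of $\scal$ this gives
$\scal^2/n+2\scal\leq0$, so $\scal\geq-2n$ everywhere. The trace of the
hypothesis shows that $\scal$ has mean $-2n$. Thus $\scal=-2n$ and
$|\Ric|^2=4n$, which forces $\Ric=-2g$.
\end{proof}

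\section{Some reminders on manifolds of dimension 3 and 5}\label{secRap}

For a simply connected manifold we view $w_2$ as a homomorphism from $H_2$ to
$\Z/2$.

\begin{Thm}[\cite{Smale}, \cite{Barden}]\label{SB}
Two closed simply connected $5$-manifolds are diffeomorphic if there is an
isomorphism of their groups $H_2$ preserving $w_2$. Such a manifold is spin$^c$
exactly when $w_2$ vanishes on the torsion of $H_2$. In that case the torsion
has the form $T\oplus T$.
\end{Thm}

A spin$^c$ manifold of this kind is thus determined by $b_2$, by $T$, and by
whether it is spin.

Next we need Kawauchi's almost identical imitations.

\begin{Thm}[\cite{Kawauchi}]\label{imit}
For every link $\mathcal L\subset S^3$ there are a hyperbolic link
$\mathcal L^*$ and a map $(S^3,\mathcal L^*)\to(S^3,\mathcal L)$ with the
following properties. The map is a diffeomorphism between tubular neighborhoods
of the links and sends exterior to exterior. It induces isomorphisms in
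homology over every covering of the exterior of $\mathcal L$. Each proper
sublink of $\mathcal L^*$ is equivalent to the corresponding sublink of
$\mathcal L$.
\end{Thm}

The last result is Thurston's Dehn filling theorem, which also holds for
orbifolds.

\begin{Thm}[\cite{Thurston}, \cite{DM}]\label{fill}
Fix a torus cusp of an orientable hyperbolic $3$-orbifold of finite volume. For
all but finitely many classes $\sigma$ in its first homology, primitive or not,
the filling along $\sigma$ is hyperbolic and its core is a geodesic. As
$\sigma\to\infty$, the radius of an embedded tube about the core tends to
infinity, and the geometry outside the tube converges to the original one. The
complex length (logarithmic holonomy) of each fixed class of the cusp tends
to $0$.
\end{Thm}

\section{Two inequalities obtained by integration by parts}\label{secIPP}

The first one is the Bochner argument of \cite{Koiso} and \cite{Mont}, applied
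factor by factor.

\begin{Prop}\label{gap}
On a manifold $Y$ of an admissible sequence, $Q(h)\geq\|h\|^2$ for every
$G$-invariant symmetric $2$-tensor $h$.
\end{Prop}

\begin{proof}
We work on the finite cover $M\times\Sigma^{d/2}$. Symmetric tensors split into
parallel subbundles preserved by $\mathring R$: multiples of the metric of one
factor, trace-free tensors of one factor, and products of $1$-forms from two
different factors. It suffices to treat each of them.

On the first kind, $-2\mathring R=4$. On the third kind, $\mathring R=0$, and
the formula $\n^*\n=\Delta_{\mathrm{Hodge}}+2$ for $1$-forms along one factor
gives $Q(h)\geq2\|h\|^2$.

For a trace-free tensor on a closed $k$-manifold of curvature $-\kappa$,
Koiso's formula (\cite{Besse}, \S12.69) reads
\begin{equation}\label{koiso}
Q(h)=\|d^\n h\|^2+\|\delta h\|^2+(k-2)\kappa\|h\|^2.
\end{equation}
We apply it along the relevant factor and discard the other derivatives. For
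$M$ this gives the result. Along $\Sigma$, the tensor $h$ is $\psi$-invariant,
so by (d) it is orthogonal to the divergence-free trace-free tensors. It is
therefore the trace-free part of $\delta^*\omega$ for some $1$-form $\omega$.
Then $\delta h=\beta\delta^*\omega=\frac12(\n^*\n+2)\omega$, so
$$\|\omega\|^2\leq\langle\delta h,\omega\rangle=\|h\|^2
\leq\|\delta h\|\,\|\omega\|.$$
Hence $\|\delta h\|\geq\|h\|$, and \eqref{koiso} concludes.
\end{proof}

\begin{Cor}\label{exterior}
There is $R_0$ such that, for $j$ large, every $G$-invariant tensor $h$ on
$(Z,\hat g)$ that vanishes on the sets $\{r\leq R_0\}$ satisfies
$$\|\n h\|^2+\|h/\rho\|^2\leq C\,Q(h).$$
\end{Cor}

\begin{proof}
View $h$ as a tensor on $(Y,g)$. The curvature of $g$ is bounded, so
Proposition \ref{gap} gives $\|\n h\|^2+\|h\|^2\leq CQ(h)$. The Euclidean Hardy
inequality in the normal discs of the $c^i$ gives
$\|h/\rho\|^2\leq C(\|\n h\|^2+\|h\|^2)$. This proves the inequality for $g$.
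On $\{r\geq R_0\}$ we have
$\sum_{k\leq2}\rho^k|\n^k(\hat g-g)|\leq CR_0^{-d}+o(1)$. So the error made in
replacing $g$ by $\hat g$ can be absorbed when $R_0$ is large.
\end{proof}

The second inequality concerns $g_S$. Let $\cH$ be the space of tensors with
$h/r$ and $\n h$ in $L^2$. Cutting off by functions of $r/r_1$, with
$r_1\to\infty$, shows that compactly supported tensors are dense in $\cH$. Put
$$e_r=\sqrt f\,\partial_r,\qquad e_\tau=f^{-1/2}\partial_\tau,\qquad
w=r^{-d-2}.$$

\begin{Prop}\label{hardy}
For $h\in\cH$ we have $\int|\n_{e_r}h|^2\geq d^2\int w|h|^2$.
\end{Prop}

\begin{proof}
The function $\phi=r^{-d}$ satisfies
$\n^*\n\phi=-r^{-d-1}(r^{d+1}f\phi')'=d^2w\phi$. For compactly supported $h$,
an integration by parts gives
$$\int|\n_{e_r}h|^2-d^2w|h|^2=\int\phi^2|\n_{e_r}(h/\phi)|^2\geq0.\qedhere$$
\end{proof}

\section{Study of the linearized equation}\label{secLin}

\subsection{The quadratic form of the model}

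We work on $(\R^2\times S^{n-2},g_S)$. Let $\cB$ be the plane field tangent to
$\R^2$, and $\cF$ the distribution tangent to the spheres, which has rank
$d+1$. The curvature operator is diagonal in any adapted orthonormal frame. The
sectional curvature is $\frac12d(d+1)w$ on $\cB$, $-\frac12dw$ on mixed planes
and $w$ on $\cF$.

Write a trace-free tensor as $h=h_0+h_1+h_2$. Here $h_1$ is the mixed part,
$h_2$ is the sum of the trace-free parts on $\cB$ and on $\cF$, and
$$h_0=a\Big(g_\cB-\frac2{d+1}g_\cF\Big),\qquad |h_0|^2=c_0a^2,\qquad
c_0=\frac{2(d+3)}{d+1}.$$
The operator $2\mathring R$ acts on $h_0$ by $d(d+3)w$ and on $h_1$ by $d\,w$.
It is negative on $h_2$. With Proposition \ref{hardy} we obtain, for trace-free
$h\in\cH$,
\begin{equation}\label{lower}
Q(h)\geq\int|\n_{e_\tau}h|^2+|\n^\cF h|^2
+w\big(-3d\,|h_0|^2+d(d-1)|h_1|^2+d^2|h_2|^2\big),
\end{equation}
where $\n^\cF$ denotes the derivatives in the directions of $\cF$. Only the
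scalar function $a$ contributes negatively.

\subsection{Fourier decomposition and the kernel of the model}

Decompose tensors into isotypic components under the isometry group
$S^1\times O(n-1)$. We call \emph{exceptional} the component on which $S^1$
acts trivially and $O(n-1)$ acts as on $\R^{n-1}$. It corresponds to moving the
new piece away from the geodesic. The next result is a Riemannian counterpart
of the mode analysis of Ishibashi and Kodama \cite{IK}. We give a direct proof.

\begin{Prop}\label{kernel}
Every $h\in\cH$ with $Lh=0$ lies in the exceptional component.
\end{Prop}

\begin{proof}
We may assume that $h$ lies in a single component, not the exceptional one, and
we show that $h=0$. By density, $Q(h)=0$. The function $\tr h$ is harmonic, so
in the same way its gradient vanishes. Since $\tr h/r\in L^2$, it is zero. By
\eqref{lower}, it is now enough to prove that $a=0$.

\medskip
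\emph{Modes depending on $\tau$.} Their frequency in $\tau$ is at least $d/2$.
Since $\n_{e_\tau}$ preserves $\cB$ and $\cF$,
$$\int|\n_{e_\tau}h|^2\geq\int\frac{d^2}{4f}|h_0|^2.$$
This strictly dominates the negative term of \eqref{lower} provided that
$wf<d/12$. Put $y=r^{-d}$. If $d=2$, then
$wf=y^2(1-y)\leq\frac4{27}<\frac16$. If $d=4$, then
$wf\leq y(1-y)\leq\frac14<\frac13$. Hence $a=0$.

\medskip
In the remaining components $h$ does not depend on $\tau$. If $a\neq0$, then on
each sphere $a$ is a spherical harmonic of one fixed degree $l\neq1$.

\medskip
\emph{Modes with $l\geq2$.} Let $Da$ be the gradient of $a$ on the unit sphere
and let $v=h(e_r,\cdot)|_\cF$, both in orthonormal frames. For a unit vector
$e\in\cF$ we have $\n_ee_r=r^{-1}\sqrt f\,e$ and $\n_ee_\tau=0$. So the
coefficient $a$ of the tensor $\n_eh$ is $r^{-1}(Da-\sqrt f\,v)(e)$. Therefore
$$|\n^\cF h|^2\geq c_0r^{-2}|Da-\sqrt f\,v|^2,\qquad |h_1|^2\geq2|v|^2.$$
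We now use $w=r^{-2}(1-f)$ and the identity
$$|Da-\sqrt f\,v|^2+(1-f)|v|^2=|v-\sqrt f\,Da|^2+(1-f)|Da|^2.$$
Inequality \eqref{lower} gives
$$0\geq\int c_0r^{-2}|v-\sqrt f\,Da|^2+\big(2d(d-1)-c_0\big)w|v|^2
+c_0w\big(|Da|^2-3d\,a^2\big).$$
The last term has nonnegative integral on each sphere, since
$l(l+d)\geq2d+4\geq3d$. Moreover $2d(d-1)>c_0$. So $v=0$, then $Da=0$, and
finally $a=0$.

\medskip
\emph{The invariant mode.} The part of $h$ that is odd under
$\tau\mapsto-\tau$ is a solution with $a=0$, so it vanishes. Thus $h$ is
diagonal, with eigenvalues $h_\tau,h_r,h_\cF$ that depend only on $r$. The form
$\beta h$ is in $L^2$ and satisfies $\n^*\n\beta h=\beta Lh=0$, so it vanishes.
Hence $\delta h=0$, and $h$ solves the linearized equation $\Ric=0$.

Let $\xi=rh_\cF/2$. On $\{r>1\}$, subtracting from $h$ the Lie derivative of
$g_S$ along $\xi\partial_r$ removes its $\cF$ component. For a metric
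$f_1d\tau^2+f_2^{-1}dr^2+r^2g_{S^{n-2}}$, the equation $\Ric=0$ gives
$(f_1/f_2)'=0$ and $(r^d(1-f_2))'=0$. Linearizing these two equations, we find
constants $b_1,b_2$ such that
$$h_\tau=b_1+\frac{\xi f'-b_2r^{-d}}{f},\qquad
h_r=2\xi'-\frac{\xi f'-b_2r^{-d}}{f},\qquad h_\cF=\frac{2\xi}r.$$
The condition $\tr h=0$ gives $\xi=-\frac{b_1r}{2(d+2)}+b\,r^{-d-1}$ for some
constant $b$. Since $h/r\in L^2$, we have $b_1=0$. Since $h$ is bounded at
$r=1$, we have $b_2=bd$. At infinity, then, $h_r=bd\,r^{-d}+O(r^{-d-2})$, and
the equation $\delta h=0$ reads
$$0=h_r'+\frac{f'}{2f}(h_r-h_\tau)+\frac{d+1}r(h_r-h_\cF)
=bd\,r^{-d-1}+O(r^{-d-3}).$$
So $b=0$ and $h=0$.
\end{proof}

\subsection{A uniform estimate}

We return to $(Z,\hat g)$.

\begin{Prop}\label{L2}
For $j$ large, every $G$-invariant tensor $h$ satisfies
$$\|h/\rho\|+\|\n h\|+\|\rho\n^2h\|\leq C\|\rho Lh\|.$$
\end{Prop}

\begin{proof}
Integration by parts and the curvature bounds give
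$$\|\n h\|+\|\rho\n^2h\|\leq C(\|\rho Lh\|+\|h/\rho\|),$$
so it suffices to bound $\|h/\rho\|$. Let $\chi$ be a cutoff function of $r$
that vanishes on the sets $\{r\leq R_0\}$ and equals $1$ outside the sets
$\{r\leq2R_0\}$. We have
$Q(\chi h)=\int\chi^2\langle Lh,h\rangle+|d\chi|^2|h|^2$. Corollary
\ref{exterior} then yields
\begin{equation}\label{concentr}
\|h/\rho\|^2\leq C\|\rho Lh\|^2+C\int_{\{r\leq2R_0\}}\rho^{-2}|h|^2.
\end{equation}

Suppose that the proposition fails. Along a subsequence there are invariant
tensors $h_j$ with $\|h_j/\rho\|^2=\e^{n-2}$ and
$\|\rho Lh_j\|^2=o(\e^{n-2})$. On each region $\{r\leq R\}$, view $\e^{-2}h_j$
as a tensor on the model. Its $\cH$ norm over that region is bounded. By
\eqref{concentr} and Rellich's theorem, for one of the geodesics a subsequence
converges in $L^2_{\mathrm{loc}}$ to a nonzero $h\in\cH$ with $Lh=0$.

By (c), the exceptional component contains no nonzero $G_j$-invariant tensor.
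So the exceptional part of each $h_j$ vanishes, and so does that of $h$. This
contradicts Proposition \ref{kernel}.
\end{proof}

\subsection{Solving the equation}

Let $C^{k,1/2}_\rho$ be the scale-invariant H\"older norms. They are computed
on balls of radius $\eta\rho$, pulled back by the exponential map so that the
injectivity radius plays no role. On $G$-invariant tensors, set
\begin{align*}
\|h\|_\cX&=\|h\|_{C^{2,1/2}_\rho}
+\e^{1-n/2}\big(\|h/\rho\|+\|\n h\|+\|\rho\n^2h\|\big),\\
\|k\|_\cY&=\|\rho^2k\|_{C^{0,1/2}_\rho}+\e^{1-n/2}\|\rho k\|.
\end{align*}

\begin{Thm}\label{surgery}
Let $(Y_j)$ be an admissible sequence, and let $Z_j$ be obtained from $Y_j$ by
surgery on the $c^i$ with their short framings. For $j$ large, $Z_j$ carries a
metric with $\Ric=-2g$ and volume $(1+o(1))\vol(Y_j)$.
\end{Thm}

\begin{proof}
By Kato's inequality, $\n^*\n|h|\leq C\rho^{-2}|h|+|Lh|$ in the weak sense. The
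mean value inequality needs only a lower Ricci bound. On the ball
$B=B(z,\eta\rho(z))$ it gives, together with \eqref{volume},
$$|h(z)|\leq C\Big(\frac1{\vol B}\int_B|h|^2\Big)^{1/2}+C\sup\rho^2|Lh|
\leq C\e^{1-n/2}\|h/\rho\|+C\sup\rho^2|Lh|.$$
Proposition \ref{L2} and the Schauder estimates now imply
$\|h\|_\cX\leq C\|Lh\|_\cY$. As $L$ is elliptic and self-adjoint, it is an
isomorphism from $\cX$ to $\cY$, and its inverse is uniformly bounded.

The error $E$ is supported in $\{r\leq2R\}$. We have $\rho^2E=O(\e^2r^2)$ for
$r\leq R$ and $\rho^2E=O(\e^2R^2+R^{-d})$ for $R\leq r\leq2R$, with the same
bounds in H\"older norm. Hence
$$\|E\|_\cY\leq C\big(\e^2R^{(n+1)/2}+R^{-d/2}\big)\longrightarrow0.$$
In each term of $\mathcal N$ we estimate one factor in H\"older norm and the
other in H\"older or $L^2$ norm. For $h,h'$ small in $\cX$ this gives
$$\|\mathcal N(h)-\mathcal N(h')\|_\cY
\leq C(\|h\|_\cX+\|h'\|_\cX)\|h-h'\|_\cX.$$
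Similarly $\|E\circ h\|_\cY\leq C\|E\|_\cY\|h\|_\cX$.

By \eqref{expansion}, the map $h\mapsto h-2L^{-1}\Phi(h)$ is therefore a
contraction of a ball of radius $C\|E\|_\cY$ in $\cX$. Its fixed point solves
$\Phi(h)=0$ and is smooth by elliptic regularity. By Lemma \ref{soliton},
$\hat g+h$ is Einstein with constant $-2$. Finally, $h\to0$ uniformly, and the
modified regions have negligible volume compared with the unit tubes. This
gives the statement on volumes.
\end{proof}

\section{Surface bundles over surgeries on periodic knots}\label{secTop}

Fix an integer $e\geq0$ and a finite group $T=\bigoplus_i\Z/k_i$. Let $\ell$ be
a prime larger than $3$ and than all the $k_i$, and put $N=3\ell$.

\subsection{The fiber}

Let $\Sigma$ be the compact Riemann surface $y^2=1+x^N$, with its metric of
curvature $-2$. It has a single point $\infty$ at infinity. Its Euler
characteristic is $3-N$ and its area is $\pi(N-3)$. Let
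$$\psi(x,y)=(e^{-2\pi i/N}x,-y).$$
This isometry has order $2N$. The quotient $\Sigma/\psi$ is a sphere with three
cone points, of orders $2$, $N$ and $2N$. In particular, $\psi$ fixes no
nonzero holomorphic quadratic differential. In the local coordinate
$x^{(N-1)/2}/y$ at $\infty$, the map $\psi$ is the rotation of angle $\pi/N$.
It exchanges the two points $(0,\pm1)$, at which $\psi^2$ is the rotation of
angle $-4\pi/N$.

Let $\cA=H_1(\Sigma;\Z)$, let $t$ be the action of $\psi$ on $\cA$, and put
$u=-t$. Then $u$ is the action of the rotation of $x$ alone. The lifts of the
segments joining consecutive branch points generate $\cA$, and $u$ permutes
them cyclically. As $\cA$ is free of rank $N-1$ and has no $u$-invariant
vector,
$$\cA\cong\Z[u]/(\Delta),\qquad\Delta=1+u+\dots+u^{N-1}.$$
Since $\Delta=1$ at $t=1$, the element $t-1$ is invertible on $\cA$.

\subsection{The base}

Let $K\subset S^3$ be a knot, with meridian $\mu$ and longitude $\lambda$. Let
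$P$ be a positive multiple of $2N$, and let $O$ be the filling of the exterior
of $K$ along $\sigma=P\mu+\lambda$. The core $\gamma$ of the filling is
homotopic to $\mu$. It normally generates $\pi_1(O)$, and $H_1(O)=\Z/P$.
Sending $\mu$ to $\psi$ makes $\cA$ a local system on $O$.

\begin{Prop}\label{knot}
There is a knot $K$ such that, for all large multiples $P$ of $2N$:
\begin{itemize}
\item[(i)] $H_1(O;\cA)\cong\Z^{2e}\oplus T\oplus T$;
\item[(ii)] $O$ is hyperbolic, $\gamma$ is a geodesic whose length and holonomy
angle tend to $0$ as $P\to\infty$, and its short framing is given by $\mu$;
\item[(iii)] $O$ has an isometry $\iota$ of finite order that preserves the
oriented geodesic $\gamma$ and acts on its normal plane, in the short framing,
by a nontrivial rotation.
\end{itemize}
\end{Prop}

\begin{proof}
We use Levine's method for realizing link polynomials \cite{Levine}; compare
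\cite{DL} for its use with periodic knots.

\medskip
\emph{The polynomials.} In $\Z[t^{\pm1},s^{\pm1}]$, with $u=-t$, put
$$p_0=us+1+(us)^{-1},\qquad
p_k=\sum_{i=0}^{k-1}(u^3s)^{2i-k+1}\quad(k\geq1).$$
Let $q>\ell$ be a prime and let $\Lambda=\Z[u,s]/(\Delta,s^q-1)$. We claim that
\begin{equation}\label{coker}
\Lambda/(p_0)\cong\Z^2,\qquad\Lambda/(p_k)\cong(\Z/k)^2\quad(1\leq k<\ell).
\end{equation}
Modulo $p_0$ we have $(us)^3=1$, so $s^{3\ell}=1$ and hence $s=1$. The quotient
is $\Z[u]/(1+u+u^2)$. Modulo $p_k$ we have $(u^3s)^{2k}=1=(u^3s)^{\ell q}$, so
$u^3s=1$, and then $u^3=s=1$. The relations become $k=0$ and
$\ell(1+u+u^2)=0$. The quotient is $(\Z/k)[u]/(1+u+u^2)$, which proves
\eqref{coker}.

Take the list made of the $p_{k_i}$ and of $e$ copies of $p_0$. Let $\Delta_0$
be the multiple of $\Delta$ by a unit that is symmetric in $t$ and equals $1$
at $t=1$. Replace each $p$ of the list by
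$$F=p+\Delta_0\cdot(1-p|_{t=1}).$$
Then $F=p$ in $\Lambda$, $F(t^{-1},s^{-1})=F(t,s)$ and $F(1,s)=1$. So $F-1$ is
a sum of terms
\begin{equation}\label{terms}
\pm\big(t^as^b+t^{-a}s^{-b}-s^b-s^{-b}\big).
\end{equation}
These polynomials do not depend on $q$.

\medskip
\emph{The link.} Let $K_0\cup A$ be the Hopf link, with respective meridians
$t$ and $s$. Its exterior is $T^2\times I$. For each $F$ take a small circle in
it, these circles forming a trivial link. For each term \eqref{terms}, band the
circle to two oppositely oriented meridians of itself, along two parallel bands
that follow a loop of class $s^b$. This does not change the isotopy class of
the link. Then push one of the two bands across $K_0$ until it follows
$t^as^b$, choosing the band according to the sign of the term.

Give all the circles framing $+1$. They are null-homotopic in $T^2\times I$,
and their equivariant linking matrix is diagonal with entries $F$. In
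$S^3\setminus A$ they are still isotopic to the original trivial link. Surgery
on them therefore gives a two-component link in $S^3$, with linking number $1$,
in which $A$ is unknotted.

Since $t-1$ is invertible in $\Lambda$, the space $T^2\times I$ is
$\Lambda$-acyclic. So the first homology of the new exterior with coefficients
in $\Lambda$ is the cokernel of the linking matrix. By \eqref{coker} it is
$\Z^{2e}\oplus T\oplus T$. By Theorem \ref{imit} there is a hyperbolic link
$K'\cup A'$ with all these properties.

\medskip
\emph{The knot.} The $q$-fold cyclic cover of $S^3$ branched over the unknot
$A'$ is $S^3$. The preimage of $K'$ is a knot $K$, since the linking number is
$1$. The manifold $O$ is the union of the $q$-fold cover of the link exterior
and of two solid tori. The cores of these solid tori act on $\cA$ by
$t^{\pm1}$, so the solid tori and their boundaries are $\cA$-acyclic.
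Mayer--Vietoris and Shapiro's lemma give (i).

Fix $q$ so large that the filling of the cusp of $A'$ along $q$ times its
meridian is hyperbolic. The deck transformation extends to $O$, and the
quotient is the filling of this orbifold along the image of $\sigma$. By
Theorem \ref{fill}, for $P$ large $O$ is hyperbolic, the deck transformation
$\iota$ is an isometry, and the complex length of $\mu$ tends to $0$. This
gives (ii). On the boundary torus, $\iota$ is a translation by $\lambda/q$
modulo $\R\mu$, that is, by $\sigma/q$ modulo $\R\mu$. In the framing given by
$\mu$ it thus rotates the normal plane of $\gamma$ by $\pm2\pi/q$. This gives
(iii).
\end{proof}

\subsection{The bundle and its surgery}

Let $M\to O$ be the cyclic cover of degree $2N$, and let
$$Y=(M\times\Sigma^{d/2})/(\Z/2N)$$
be the flat bundle over $O$ whose monodromy along $\gamma$ is $\psi$ on each
factor. The fixed point $\infty$ defines a section. Let $c^1$ be the lift of
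$\gamma$ to this section. When $n=5$, the points $(0,\pm1)$ sweep out a second
closed geodesic $c^2$, which covers $\gamma$ twice. We take $m=1$ or $m=2$ if
$n=5$, and $m=1$ if $n=7$.

The isometry $\iota$ acts trivially on $H_1(O)$. It therefore lifts to $M$,
where it commutes with the deck group, and so it acts on $Y$. Let $G$ be the
finite group generated by this lift and by the action of $\psi$ on each factor
$\Sigma$.

\begin{Lem}\label{isadm}
Let $\ell\to\infty$, and for each $\ell$ take $P$ large enough. Then the
manifolds $Y$ form an admissible sequence, and $\vol(Y)\to\infty$.
\end{Lem}

\begin{proof}
The holonomy angles of the $c^i$ are at most $4\pi/N$ along $\Sigma$, and at
most twice that of $\gamma$ along $O$. Their lengths are once or twice that of
$\gamma$. This gives (a). A vector fixed by $\psi^2$ on each factor is
horizontal, and $\iota$ fixes no horizontal normal vector. This gives (c).
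Condition (d) holds by construction.

The surface $\Sigma$ is tiled by triangles with angles $\pi/2$, $\pi/N$ and
$\pi/2N$. For $N$ large, the unit discs about $\infty$ and $(0,\pm1)$ are
therefore embedded and disjoint. The tube about $\gamma$ is as wide as we wish,
so the first part of (b) holds. Now fix $\ell$ and let $P\to\infty$. By Theorem
\ref{fill}, balls of radius $1/2$ in $O$ have volume at least a constant times
the length of $\gamma$: inside the tube they contain a slab of that thickness,
and outside it the injectivity radius is bounded below. Unit balls of $Y$ thus
have volume at least $C_\ell^{-1}\e$, which exceeds $\e^{n-2}$ for $P$ large.

Finally, $\vol(Y)=\vol(O)\,(\pi(N-3))^{d/2}$, and the volumes of hyperbolic
$3$-manifolds are bounded below.
\end{proof}

Let $Z$ be the result of surgery on $c^1,\dots,c^m$.

\begin{Prop}\label{topo}
The manifold $Z$ is simply connected. If $n=5$, then
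$$H_2(Z)\cong\Z^{1+m+2e}\oplus T\oplus T,$$
$w_2$ vanishes on the torsion, and $Z$ is spin if and only if $P/2N$ is even.
\end{Prop}

\begin{proof}
Let $W$ be the trace of the surgery, that is, $Y\times I$ with a $2$-handle
attached along each $c^i$. It is obtained from $Z\times I$ by attaching handles
of index $n-1\geq4$. So $Z$ and $W$ have the same $\pi_1$, $H_2$ and $w_2$.

\medskip
\emph{Fundamental group.} The section gives
$\pi_1(Y)=\pi_1(\Sigma,\infty)^{d/2}\rtimes\pi_1(O)$. Killing $c^1$ kills
$\pi_1(O)$. What remains is generated by copies of the largest quotient of
$\pi_1(\Sigma,\infty)$ on which $\psi$ acts trivially. This quotient is the
orbifold group of $\Sigma/\psi$ modulo its generator of order $2N$, namely
$\langle a,b\mid a^2=b^N=ab=1\rangle$. It is trivial because $N$ is odd.

\medskip
\emph{Homology.} From now on $n=5$. Consider the Serre spectral sequence of
$Y\to O$. We have $H_0(O;\cA)=0$ and $H_2(O)=0$. The differentials leaving the
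bottom row vanish, because there is a section. The fiber meets the section
once, so it generates a direct summand $\Z$ of $H_2(Y)$. Thus
$$H_1(Y)=\Z/P,\qquad H_2(Y)=\Z\oplus H_1(O;\cA).$$
The exact sequence $0\to H_2(Y)\to H_2(W)\to\Z^m\to H_1(Y)$ now gives the
stated group. Modulo $H_2(Y)$, a basis of $H_2(W)$ consists of a class
$\alpha_1$ that runs $P$ times over the first handle and, if $m=2$, a class
$\alpha_2$ given by a homology between $c^2$ and $2c^1$.

\medskip
\emph{The class $w_2$ on $H_2(Y)$.} We have $TY=TO\oplus V$, where $TO$ is
trivial and $V$ is the vertical plane bundle. The rational Euler class of $V$
is $\chi(\Sigma)$ times the dual of the section, as one sees on
$M\times\Sigma$. Since $\chi(\Sigma)$ is even, $w_2$ vanishes on $H_2(Y)$. This
subgroup contains all the torsion.

\medskip
\emph{The class $w_2$ on $\alpha_1$.} The manifold $W$ contains the trace $W'$
of the surgery on $\gamma$ in the section $O$. The framing is $\mu$, so $W'$ is
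the trace of the $P$-surgery on $K$, turned upside down. We take for $\alpha_1$
the generator of $H_2(W')$. Its self-intersection is $\pm P$, which is even, so
$w_2(TW')$ vanishes on it. The normal bundle of $W'$ is flat over $O\times I$.
Over the handle it is extended by the short framing, so it has total curvature
$\pm\pi/N$ on the core disc. Its Euler number on $\alpha_1$ is therefore
$\pm P/2N$, and
$$w_2(\alpha_1)=P/2N\bmod2.$$

\emph{The class $w_2$ on $\alpha_2$.} The part $Y_\gamma$ of $Y$ lying over
$\gamma$ is the mapping torus of $\psi$, and $H_1(Y_\gamma)=\Z$. So we may take
the homology between $c^2$ and $2c^1$ inside $Y_\gamma$. Trivialize $TO$ along
$\gamma$ by the tangent vector and the short framing.

The form $\omega=dx/y$ vanishes only at $\infty$, to the even order $N-3$. It
satisfies $\psi^*\omega=e^{i\theta}\omega$ with $\theta=\pi-2\pi/N$. Turning
$\omega$ at constant speed through the angle $\theta$ along $\gamma$, in the
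appropriate direction, we get a section of $V^*$ over $Y_\gamma$. Since its
zero has even order, these data define a spin structure on $TY|_{Y_\gamma}$.

Along $c^2$ the section turns through $2\theta=2\pi-4\pi/N$. It thus differs
from the short framing by exactly one full turn. This is the condition for the
spin structure to extend over the handle attached along $c^2$. The class
$\alpha_2$ runs an even number of times over the other handle, so
$w_2(\alpha_2)=0$.
\end{proof}

\section{Einstein metrics on simply connected manifolds}\label{secMain}

It remains to put the pieces together.

\begin{Thm}\label{main}
Let $Z$ be a closed simply connected spin$^c$ $5$-manifold with $b_2(Z)\geq2$.
Then $Z$ carries a sequence of metrics $g_j$ with $\Ric(g_j)=-2g_j$ and
$\vol(Z,g_j)\to\infty$.
\end{Thm}

\begin{proof}
By Theorem \ref{SB} we can write $H_2(Z)=\Z^{1+m+2e}\oplus T\oplus T$, with
$m\in\{1,2\}$ and $e\geq0$. Carry out the construction of section \ref{secTop}
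for a sequence of primes $\ell_j\to\infty$. Take $P$ as large as Lemma
\ref{isadm} requires, with $P/2N$ even if $Z$ is spin and odd otherwise. By
Proposition \ref{topo} and Theorem \ref{SB}, every surgered manifold $Z_j$ is
diffeomorphic to $Z$. By Lemma \ref{isadm} and Theorem \ref{surgery}, for $j$
large it carries a metric with $\Ric=-2g$, and the volumes of these metrics
tend to infinity.
\end{proof}

\begin{Cor}
For every $k\geq2$, the manifold $\#k(S^2\times S^3)$ carries both an Einstein
metric of positive scalar curvature and one of negative scalar curvature.
\end{Cor}

\begin{proof}
It carries a Sasaki--Einstein metric (\cite{BG}, chapter 11, and
\cite{Kollar2}), and Theorem \ref{main} applies to it.
\end{proof}

\begin{Cor}
On each manifold of Theorem \ref{main}, the Einstein constants of unit volume
Einstein metrics are unbounded below.
\end{Cor}

\begin{proof}
Rescaled to unit volume, $g_j$ has constant $-2\vol(Z,g_j)^{2/5}$.
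\end{proof}

\begin{Cor}
In every dimension $n\geq4$ there is a closed simply connected Einstein
manifold of negative scalar curvature.
\end{Cor}

\begin{proof}
For $n$ even this is classical: take a smooth projective hypersurface of large
degree, with its Aubin--Yau metric. For $n=5$, use Theorem \ref{main}. For
$n=7$, combine Lemma \ref{isadm}, Proposition \ref{topo} and Theorem
\ref{surgery}. For odd $n\geq9$, take the product of a $5$-dimensional example
and an even-dimensional one, scaled to have the same Einstein constant.
\end{proof}

\end{document}
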